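\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Set-up}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}
\setlist[enumerate]{label=\textup{(\thetheorem.\arabic*)},leftmargin=*}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\FS}{FS}
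\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Asymptotic GIT-semistable reduction of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which degenerations of polarized complex abelian varieties have an asymptotically Chow semistable limit. Such a limit exists if and only if the monodromy form of the degeneration is matroidal. In particular it always exists in dimension at most three and for Jacobians, whereas the moduli spaces of polarized abelian varieties of dimension at least four have no asymptotic GIT compactification.
\end{abstract}

\maketitle

\section{Introduction}

A central task in moduli theory is to compactify a moduli space so that the boundary points still represent varieties. Geometric invariant theory (GIT) offers a general recipe \cite{MFK94}. One embeds the varieties by the $k$-th power of their polarization and keeps the limits whose Chow points are semistable. The outcome depends a priori on $k$. For curves of genus at least two Mumford \cite{Mum77} proved that it does not once $k\geq 5$: the limits are the Deligne--Mumford stable curves.

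This raises the question whether, in higher dimensions, every degeneration has a single limit that is semistable for all large, or all sufficiently divisible, $k$. When this holds one says that the moduli problem has an \emph{asymptotic GIT compactification}. For canonically polarized varieties Wang and Xu \cite{WX14} answered the question negatively. They showed that the only candidate is the stable limit of the minimal model program, whose singularities may be unstable.

Abelian varieties are the other class of examples for which GIT was created. Here there is no unique candidate, since a degeneration usually has infinitely many semi-log-canonical limits with trivial canonical class. For a fixed embedding the picture is well understood. Kempf \cite{Kem78} proved that smooth abelian varieties are stable. Building on \cite{Mum72} and \cite{AN99}, Nakamura \cite{Nak99} constructed limits whose Hilbert points have closed orbits. (The word ``asymptotic'' in that context refers to the degree of the Hilbert point, not to $k$.) More recently Goto \cite{Got26} studied the corresponding non-archimedean balanced metrics on totally degenerate abelian varieties. However, passing to the $k$-th power of the polarization multiplies the number of components of Nakamura's limit by $k^r$, where $r$ is the toric rank. Since semistable limits are not unique, this does not decide whether some other limit works for all $k$. The purpose of this paper is to settle that question.

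Let $A$ be an abelian variety over $K=\bC((t))$ and $L$ an ample line bundle on $A$. A \emph{model of index $d$} is a flat projective extension $\cX$ of $A$ over the valuation ring of a finite extension of $K$, together with an ample line bundle $\cL$ extending $L^d$. For a large multiple $k$ of $d$, we call the model \emph{semistable at level $k$} if its special fiber, embedded by the complete linear system of $\cL^{k/d}$, is Chow semistable.

\begin{theorem}\label{thm:main1}
Let $g$ be a positive integer.
\begin{enumerate}
\item\label{it:low} If $g\leq 3$, then every $g$-dimensional polarized abelian variety over $K$ has a model of index one that is semistable at all sufficiently large levels.
\item\label{it:high} If $g\geq 4$, then for every polarization type there is a $g$-dimensional polarized abelian variety of that type over $K$, each of whose models is semistable at only finitely many levels.
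\end{enumerate}
\end{theorem}

Semistability of the Hilbert points of all large degrees implies Chow semistability. Hence \ref{it:high} also rules out an asymptotic compactification based on Hilbert points.

\subsection{A criterion in terms of monodromy}
Theorem~\ref{thm:main1} comes from a criterion that applies to each degeneration separately. Let $X\simeq\bZ^r$ be the character lattice of the toric part of the semi-abelian reduction of $A$, and let $N$ be its dual. The polarization defines a positive definite form $b$ on $X$, the \emph{monodromy form} (see Set-up~\ref{set:unif}). For a principal polarization it is the usual monodromy pairing.

\begin{definition}[cf.~\cite{ER94}, \cite{MV12}]
The form $b$ is \emph{matroidal} if $b(x,x)=\sum_i w_i\,n_i(x)^2$, with $w_i>0$ and $n_i\in N\setminus\{0\}$, where any $r$ linearly independent $n_i$ form a basis of $N$.
\end{definition}

\begin{theorem}\label{thm:main2}
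For a polarized abelian variety $(A,L)$ over $K$ the following are equivalent.
\begin{enumerate}
\item\label{it:mat} The monodromy form is matroidal.
\item\label{it:all} Some normal model of index one, with reduced special fiber, is semistable at all sufficiently large levels.
\item\label{it:inf} Some model is semistable at infinitely many levels.
\end{enumerate}
\end{theorem}

For the Jacobian of a curve whose stable reduction has dual graph $\Gamma$, one has $X=H_1(\Gamma,\bZ)$, and $b$ is a positive combination of the squares of the edge coordinates. These coordinates form a unimodular system, so we obtain the following.

\begin{corollary}
The Jacobian of any smooth projective curve over $K$, with its theta polarization, has a model that is semistable at all sufficiently large levels.
\end{corollary}

\subsection{Outline of the proofs}
By work of Burnol \cite{Bur92} and Zhang \cite{Zha96}, the semistable models at level $k$ are those that minimize a Chow height. Write $\Delta_k(\cX,\cL)\geq 0$ for the amount by which the normalized height of a model exceeds the minimum (Notation~\ref{not:defect}).

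As in \cite{WX14} and \cite{Oda13}, the term of order $1/k$ in $\Delta_k$ forces the components of a good model to lie on the essential skeleton. Such a model is described by a piecewise affine convex function $u$ on $X_\bR$. Its height compares a lattice sum with an integral, as it does for toric varieties \cite{Don02}, \cite{Ono13}. The resulting formula is
\[
\Delta_k=\int (I_ku-u),
\]
where $I_k$ is linear interpolation on a Delaunay triangulation of $\frac1kX$.

\subsubsection{Toric rank one}
Here $I_ku=u$ as soon as the break points of $u$ lie in $\frac1k\bZ$. This is why a fixed polygon of rational curves remains a semistable limit of a Tate curve at all large levels, although the limit with closed orbit acquires more and more sides.

\subsubsection{Higher toric rank}
Now $u$ breaks along pieces of hyperplanes, and these must avoid the interiors of arbitrarily small Delaunay simplices. Only a unimodular system of directions can do so. On the other hand the breaks must add up to $b$. Together these two conditions say that $b$ is matroidal. The obstruction is thus of order $1/k^2$.

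\subsection{The best possible models}
When $b$ is not matroidal we can say exactly how close a model can come to being semistable. Put $q(x)=\frac12b(x,x)$ and let $I_1q$ be the lower convex hull of $q|_X$. Let $c(b)$ be the mean value of the periodic function $I_1q-q$, and let
\[
p(b)=\sup\Big\{\sum w_i \;\Big|\; b=\sum w_in_i^2,\ w_i>0,\ n_i\in N\text{ primitive}\Big\}.
\]

\begin{theorem}\label{thm:defect}
We have
\[
\inf_{(\cX,\cL)}\ \liminf_{k\to\infty}\ k^2\Delta_k(\cX,\cL)=c(b)-\frac{p(b)}{12},
\]
where $k$ runs through the multiples of the index. This number is positive unless $b$ is matroidal.
\end{theorem}

The function $c$ is linear on the cones of the second Voronoi decomposition, and $p$ is the support function of the perfect cone decomposition. So the first decomposition governs each finite level, and the second governs the behavior of a fixed model. This matches the theorem of Melo and Viviani \cite{MV12} that the cones common to both are the matroidal ones.

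\section{Preliminaries}

We normalize $|t|=e^{-1}$ and replace $K$ by a finite extension whenever convenient. All constructions below commute with such extensions. We set $g=\dim A$, $V_k=H^0(A,L^k)$ and $N_k=\dim V_k=k^g(L^g)/g!$.

\subsection{Models, metrics and norms}
A model $(\cX,\cL)$ of index $d$ defines a metric $\phi$ on $L$ over the Berkovich space $A^\an$, for which the local generators of $\cL$ have length one in $L^d$. We write $\chi_{k,\phi}$ for the supremum norm on $V_k$.

\begin{definition}
A \emph{lattice norm} on $V_k$ is a norm $\chi$ having an orthonormal basis over some finite extension of $K$. For $k\geq3$ such a basis embeds $A$ in $\mathbb P^{N_k-1}$. The closure of $A$ over the valuation ring, together with $\cO(1)$, is a model $\cX_\chi$ of index $k$. Its metric is denoted by $\FS(\chi)$. It is characterized by $\max_{\theta\neq0}\|\theta\|(z)/\chi(\theta)=1$ for all $z\in A^\an$.
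\end{definition}

After base change, any two models are dominated by a regular projective model $\cW$ whose special fiber $\sum W_i$ is reduced with simple normal crossings \cite{KKMS73}. We call $\cW$ a \emph{reduced snc model}, and write $\xi_i\in A^\an$ for the divisorial point of $W_i$. If $\cM$ is the pullback of $\cL$ to $\cW$, then the $\xi_i$ with $\cM^g\cdot W_i>0$ are the \emph{Shilov points} of $\phi$.

\begin{lemma}\label{lem:shilov}
For every multiple $k$ of $d$, the norm $\chi_{k,\phi}$ is the lattice norm with unit ball $H^0(\cW,\cM^{k/d})$, and every section attains its supremum at a Shilov point. Conversely, a finite set on which all these suprema are attained contains every Shilov point.
\end{lemma}

\begin{proof}
The Shilov points correspond to the components of the special fiber of the normalization of $\cX$. These have multiplicity one, so the first statement follows from normality.

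Suppose that a finite set $S$ misses a Shilov point. Then no point of $S$ reduces to the generic point of the corresponding component. Hence on the normalization some section of a power of $\cL$ vanishes at the reductions of all points of $S$, but not on that component. This section has norm one, and has length less than one on $S$.
\end{proof}

\subsection{Uniformization}
We use the following facts. See \cite{BL91}, \cite[Ch.~II--III]{FC90} and \cite{FRSS18} for uniformization and theta functions, \cite[\S6.5]{Ber90} for the skeleton, and \cite{GK17} for the canonical metric. For a function $u$ on $X_\bR$ we write $u^*(\nu)=\sup_x(\langle x,\nu\rangle-u(x))$.

\begin{setup}\label{set:unif}
After a finite extension $A^\an=G^\an/M$. Here $M$ is a lattice, and $\pi\colon G\to B$ is an extension of an abelian variety $B$ with good reduction by a split torus with character lattice $X$. Line bundles on $B$ are metrized by their extensions to the abelian scheme.
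\begin{enumerate}
\item Each $m\in X$ gives a line bundle $P_m\in\operatorname{Pic}^0(B)$ and a trivialization $z^m$ of $\pi^*P_m^{-1}$. The equations $\log\|z^m\|=\langle m,\nu\rangle$ define a map $\nu\colon G^\an\to N_\bR$, which identifies $M$ with a lattice $\Lambda\subset N_\bR$.
\item The pullback of $L$ to $G^\an$ is $\pi^*H$ for an ample line bundle $H$ on $B$. There are a sublattice $Y\subset X$ of finite index and a positive definite rational form $b$ on $X_\bR$ with $\Lambda=\{b(y,\cdot)\mid y\in Y\}$. This $b$ is the monodromy form.
\item\label{it:fourier} Every $\theta\in V_k$ has an expansion $\sum_{m\in X}\pi^*\theta_m\,z^m$ with $\theta_m\in H^0(B,H^k\otimes P_m)$. As $m$ runs through representatives of $X/kY$, the $\theta_m$ can be chosen freely and determine $\theta$. There is a rational polynomial $q(x)=\frac12b(x,x)+(\text{linear})$, independent of $k$, such that $\|\theta_m\|e^{kq(m/k)}$ depends only on $m$ modulo $kY$. Here $\|\theta_m\|$ is the supremum norm.
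\item\label{it:gauss} The map $\nu$ has an $M$-equivariant section $\sigma$ with
\[
\|\theta\|_H(\sigma(\nu))=\max_m\|\theta_m\|e^{\langle m,\nu\rangle}.
\]
The image $\Sigma\subset A^\an$ of $\sigma(N_\bR)$ is the \emph{canonical skeleton}.
\item\label{it:can} The metric $\|\cdot\|_He^{-q^*\circ\nu}$ descends to N\'eron's canonical metric on $L$. Up to constant factors, canonical metrics are compatible with tensor powers, isomorphisms and translations.
\end{enumerate}
\end{setup}

From now on $q$ is the polynomial in \ref{it:fourier}. Its linear term does not affect $c(b)$.

\begin{theorem}[{\cite[Prop.~4.3.2]{HN18}, together with \cite[\S4]{MN15}}]\label{thm:skel}
The canonical skeleton is the essential skeleton of $A$. In particular, let $\cW$ be a reduced snc model and let $K_\cW=\sum a_iW_i$ be the divisor of an invariant $g$-form, scaled so that $\min a_i=0$. Then $\xi_i\in\Sigma$ if and only if $a_i=0$.
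\end{theorem}

\section{Convex functions and the reduction to the skeleton}

The goal of this section is Theorem~\ref{thm:key}, which reduces the study of arbitrary models to that of convex functions.

\subsection{Models attached to convex functions}

\begin{definition}
A function $u\colon X_\bR\to\bR$ is \emph{polyhedral} if it is a locally finite maximum of rational affine functions and $u-q$ is $Y$-periodic. Its \emph{faces} are the sets on which the functions $\langle\cdot,\nu\rangle-u$ attain their maximum. They form a $Y$-periodic decomposition of $X_\bR$ into rational polytopes. Faces of codimension one are called \emph{walls}.
\end{definition}

Let $u$ be polyhedral or equal to $q$. Then $u^*-q^*$ is $\Lambda$-periodic, so $\|\cdot\|_He^{-u^*\circ\nu}$ descends to a metric $\phi_u$ on $L$. By \ref{it:fourier},
\[
\chi_{k,u}(\theta)=\max_m\|\theta_m\|e^{ku(m/k)}
\]
is a lattice norm on $V_k$. We put $X_k=\frac1kX$.

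\begin{lemma}\label{lem:toric}
Let $u$ be polyhedral or equal to $q$.
\begin{enumerate}
\item\label{it:sup} The supremum norm of $\phi_u$ on $V_k$ is $\chi_{k,u}$. If $u$ is polyhedral, then the suprema are attained on a finite subset of $\Sigma$ that does not depend on $k$.
\item\label{it:FS} Let $u$ be polyhedral and $k\geq3$. Suppose that every face contains a point $x\in X_k$, but no other point of $x+Y$. Then $\FS(\chi_{k,u})=\phi_u$.
\item\label{it:model} If $u$ is polyhedral with vertices in $X_d$, then $\phi_u$ is the metric of a normal model of index $d$ with reduced special fiber.
\end{enumerate}
\end{lemma}

\begin{proof}
On the fiber over a point $\nu\in N_\bR$ we have $\|\theta\|_H\leq\max_m\|\theta_m\|e^{\langle m,\nu\rangle}$, with equality at $\sigma(\nu)$. Moreover $\sup_\nu(\langle m,\nu\rangle-ku^*(\nu))=ku(m/k)$. For polyhedral $u$ this supremum is attained at a slope of $u$, and there are finitely many slopes modulo $\Lambda$. This proves \ref{it:sup}.

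For \ref{it:FS}, let $z\in G^\an$. Choose $x=m/k$ as in the statement, in the face where $\langle\cdot,\nu(z)\rangle-u$ is maximal. The bundle $H^k\otimes P_m$ is globally generated on the abelian scheme, so it has a section $\theta_m\neq0$ that attains its supremum at $\pi(z)$. Let $\theta\in V_k$ have this coefficient and no nonzero coefficients outside $m+kY$. At $z$ the $m$-th term of $\theta$ has $\phi_u$-length $\chi_{k,u}(\theta)$, and all other terms are strictly shorter. Hence $\theta$ has length $\chi_{k,u}(\theta)$ at $z$. Together with \ref{it:sup} this gives $\FS(\chi_{k,u})=\phi_u$.

For \ref{it:model}, let $j\geq\max(r+1,3)$. Every face $F$ has a point $x\in X_{dj}$ in its relative interior. If $x+y\in F$ with $y\in Y$, then $F+y\subset F$, so $y=0$. Thus \ref{it:FS} applies at the levels $dj$ and $d(j+1)$. Let $\cX$ be the normalized closure of $A$ in the product of the two resulting models, after a base change that makes its special fiber reduced. The pullbacks $\cL_1,\cL_2$ of the two bundles $\cO(1)$ define the same metric on $L$, so $\cL_1^{j+1}=\cL_2^j$. Therefore $\cL=\cL_2\otimes\cL_1^{-1}$ extends $L^d$ and defines $\phi_u$. It is ample because $\cL^{2j+1}=\cL_1\otimes\cL_2$.
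\end{proof}

\subsection{Interpolation}

\begin{notation}\label{not:interp}
The faces of the lower convex hull of $q|_X$ form the Delaunay decomposition of $b$. Fix an $X$-periodic triangulation $\cT$ with vertex set $X$ that refines it, for instance the Delaunay decomposition of a generic form close to $b$. Let $I_kf$ be the function that agrees with $f$ on $X_k$ and is affine on the simplices of $\frac1k\cT$. We have $I_kf\geq f$ for convex $f$. The function $I_kq$ is polyhedral, and its faces are the Delaunay cells scaled by $1/k$.

For a $Y$-periodic function $f$ we write $\int f$ for its mean value. By scaling, $\int(I_kq-q)=c(b)/k^2$.

For a lattice norm $\chi$ on $V_k$, let $\det\chi$ be the induced norm on $\det V_k$, and put
\[
v_k(\chi)=-\frac1{kN_k}\log\frac{\det\chi}{\det\chi_{k,q}}.
\]
We abbreviate $v_k(\chi_{k,\phi})$ to $v_k(\phi)$.
\end{notation}

\begin{lemma}\label{lem:interp}
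For polyhedral $u$, the numbers $v_k(\phi_u)$ converge to $E(\phi_u):=-\int(u-q)$, and
\[
E(\phi_u)-v_k(\phi_u)=\int(I_ku-u)-\frac{c(b)}{k^2}.
\]
\end{lemma}

\begin{proof}
The spaces $H^0(B,H^k\otimes P_m)$ all have the same dimension. So $-v_k(\phi_u)$ is the average of $u-q$ over $X_k/Y$, which converges to $\int(u-q)$. The piecewise affine basis functions attached to the vertices of $\frac1k\cT$ are translates of one another and sum to one. Hence this average equals $\int I_k(u-q)$, and the formula follows.
\end{proof}

\subsection{Arbitrary models}

\begin{proposition}\label{prop:RR}
Let $\phi,\phi'$ be the metrics of two models of index $d$. Let $\cM$ and $\cM'=\cM(-Z)$ be the pullbacks of their line bundles to a common reduced snc model $\cW$, where $Z$ is vertical. Let $e^{-\varepsilon}$ be the absolute value of a uniformizer, and put
\[
E(\phi,\phi')=\frac{\varepsilon\sum_{i=0}^gZ\cdot\cM^i\cdot\cM'^{\,g-i}}{(g+1)d^{g+1}(L^g)},
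\qquad
\Ent(\phi)=\frac{\varepsilon\sum_ia_i\,(\cM^g\cdot W_i)}{d^g(L^g)}.
\]
Then, for multiples $k$ of $d$,
\[
v_k(\phi)-v_k(\phi')=E(\phi,\phi')-\frac{\Ent(\phi)-\Ent(\phi')}{2k}+O(k^{-2}).
\]
\end{proposition}

\begin{proof}
Adding a multiple of the special fiber to $Z$ changes both sides by the same constant, so assume that $Z$ is effective. Let $j=k/d$.

The morphism from $\cW$ to the normalization of either model is an isomorphism outside a subset of the special fiber of dimension at most $g-1$. By the Leray spectral sequence and Serre vanishing, the higher cohomology groups of $\cM^j$ and $\cM'^{\,j}$ have length $O(j^{g-1})$. Up to an error of this size, the length of $H^0(\cM^j)/H^0(\cM'^{\,j})$ is therefore the Euler characteristic of $\cM^j|_{jZ}$. By Riemann--Roch the latter is
\[
\frac{j^{g+1}}{(g+1)!}\sum_{i=0}^gZ\cdot\cM^i\cdot\cM'^{\,g-i}
-\frac{j^g}{2\,g!}\,K_\cW\cdot(\cM^g-\cM'^{\,g})+O(j^{g-1}).
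\]
Multiply by $\varepsilon/(kN_k)$ and use Lemma~\ref{lem:shilov}.
\end{proof}

\begin{theorem}\label{thm:key}
Let $\phi$ be the metric of a model of index $d$, and let $k$ run through the multiples of $d$. Then $E(\phi):=\lim v_k(\phi)$ exists, and one of the following holds.
\begin{enumerate}
\item\label{it:ent} We have $\liminf k\big(E(\phi)-v_k(\phi)\big)>0$.
\item\label{it:poly} There is a polyhedral function $u$ with vertices in $X_d$ such that $\chi_{k,\phi}=\chi_{k,u}$ for all $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \ref{it:model}, $\phi'=\phi_{I_1q}$ comes from a model of index one, and hence from one of index $d$. Its Shilov points lie in $\Sigma$, by \ref{it:sup} and Lemma~\ref{lem:shilov}. So $\Ent(\phi')=0$ by Theorem~\ref{thm:skel}. Lemma~\ref{lem:interp} and Proposition~\ref{prop:RR} now show that $E(\phi)$ exists, and that
\[
E(\phi)-v_k(\phi)\geq\frac{\Ent(\phi)}{2k}-O(k^{-2}).
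\]
If $\Ent(\phi)>0$, then \ref{it:ent} holds.

Otherwise $\Ent(\phi)=0$, and all Shilov points of $\phi$ lie in $\Sigma$ by Theorem~\ref{thm:skel}. Their preimage $S\subset N_\bR$ is a finite union of cosets of $\Lambda$. Write the metric $\phi$ at $\sigma(\nu)$ as $\|\cdot\|_He^{-f(\nu)}$, so that $f-q^*$ is $\Lambda$-periodic. Define
\[
u(x)=\max_{\nu\in S}\big(\langle x,\nu\rangle-f(\nu)\big).
\]
This maximum is locally finite because $f$ grows quadratically, and $u-q$ is $Y$-periodic. By Lemma~\ref{lem:shilov} and \ref{it:gauss},
\[
\chi_{k,\phi}(\theta)=\max_{\nu\in S}\max_m\|\theta_m\|e^{\langle m,\nu\rangle-kf(\nu)}=\max_m\|\theta_m\|e^{ku(m/k)}.
\]
Since these are lattice norms, $u$ takes rational values at rational points. So $u$ is polyhedral.

It remains to locate the vertices. For large $k$ we have $\phi=\FS(\chi_{k,\phi})$, and \ref{it:gauss} gives
$f(\nu)=\max_{x\in X_k}(\langle x,\nu\rangle-u(x))$ for all $\nu$. Letting $k\to\infty$ shows that $f=u^*$. Hence, for all large multiples $k$ of $d$, every face of $u$ meets $X_k$. The vertices therefore lie in $X_k\cap X_{k+d}=X_d$.
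\end{proof}

\section{Asymptotic semistability and monodromy}

We now combine Theorem~\ref{thm:key} with the description of semistability by heights, which we recall first.

\subsection{Background on Chow heights}
For a lattice norm $\chi$ on $V_k$, with $k\geq3$, put
\[
h_k(\chi)=E(\FS(\chi))-v_k(\chi).
\]
This does not change when $\chi$ is rescaled. We call $\chi$ \emph{semistable} if the special fiber of $\cX_\chi\subset\mathbb P^{N_k-1}$ is Chow semistable.

\begin{lemma}[cf.~\cite{Bur92}, \cite{Zha96}]\label{lem:min}
Suppose that $\chi_0$ is semistable. Then $h_k(\chi)\geq h_k(\chi_0)$ for every lattice norm $\chi$, with equality if and only if $\chi$ is semistable.
\end{lemma}

\begin{proof}
The Chow form $C$ of $A$ is a polynomial function on $V_k^{g+1}$, of degree $D=k^g(L^g)$ in each variable. Let $\|C\|_\chi$ be the largest absolute value of its coefficients in an orthonormal basis for $\chi$. The identification of the Chow line with the Deligne pairing \cite[Thm.~1.4]{Zha96} gives
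\[
\log\|C\|_\chi-\log\|C\|_{\chi_0}=(g+1)kD\cdot E\big(\FS(\chi),\FS(\chi_0)\big).
\]
Rescale $\chi$ so that $v_k(\chi)=v_k(\chi_0)$. By Proposition~\ref{prop:RR} the right side is then a positive multiple of $h_k(\chi)-h_k(\chi_0)$. Moreover we can choose orthonormal bases for the two norms that differ by an element of $\SL_{N_k}$.

Let $P$ be a homogeneous $\SL_{N_k}$-invariant of degree $j>0$ with complex coefficients. The value $P(C)$ is the same in both bases, and $|P(C)|\leq\|C\|_\chi^j$. Equality holds for some $P$ exactly when $\chi$ is semistable. The same statements hold for $\chi_0$, and the lemma follows.
\end{proof}

\subsection{The minimal height}
The semistability in the next statement is an instance of Kempf's theta group argument. It is essentially contained in \cite{Nak99}; compare also \cite{Got26}.

\begin{proposition}\label{prop:min}
For all large $k$, the norm $\chi_{k,q}$ is semistable and $h_k(\chi_{k,q})=-c(b)/k^2$.
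\end{proposition}

\begin{proof}
The theta group of $L^k$ has a finite subgroup $\Gamma$ that acts irreducibly on $V_k$ \cite{Mum66}. By \ref{it:can} and \ref{it:sup}, $\Gamma$ preserves $\chi_{k,q}$ up to constant factors, and these are trivial because $\Gamma$ is finite. So $\Gamma$ acts on the reduction of the unit ball, with the same character, and hence irreducibly. It fixes the Chow point of the special fiber. The stabilizer of an unstable point lies in a proper parabolic subgroup \cite[Cor.~3.5]{Kem78}, so this Chow point is semistable.

The faces of $I_kq$ have diameter $O(1/k)$ and vertices in $X_k$. For large $k$, \ref{it:FS} therefore applies to $\chi_{k,I_kq}=\chi_{k,q}$. Thus $h_k(\chi_{k,q})=E(\phi_{I_kq})=-\int(I_kq-q)$.
\end{proof}

\begin{notation}\label{not:defect}
Let $(\cX,\cL)$ be a model of index $d$ with metric $\phi$, and let $k$ be a large multiple of $d$. Let $\chi_k$ be the lattice norm with unit ball $H^0(\cX,\cL^{k/d})$. Then $\cX_{\chi_k}=\cX$, and its special fiber is embedded by a complete linear system. We put
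\[
\Delta_k(\cX,\cL)=h_k(\chi_k)+c(b)/k^2 .
\]
By Lemma~\ref{lem:min} and Proposition~\ref{prop:min}, $\Delta_k\geq0$, with equality if and only if the model is semistable at level $k$. We have $\FS(\chi_k)=\phi$ and $\chi_k\geq\chi_{k,\phi}$, so
\begin{equation}\label{eq:defect}
\Delta_k(\cX,\cL)\geq E(\phi)-v_k(\phi)+c(b)/k^2 .
\end{equation}
Equality holds if $\cX$ is normal with reduced special fiber. In case \ref{it:poly} the right side equals $\int(I_ku-u)$, by Lemma~\ref{lem:interp}.
\end{notation}

\subsection{The contribution of a wall}
Let $\beta$ be the $1$-periodic function with $\beta(s)=\frac12s(1-s)$ on $[0,1]$. Its mean value is $\frac1{12}$. The function $\psi(s)=\frac12s^2+\beta(s)$ is convex and piecewise affine, and its slope jumps by one at each integer. For primitive $n\in N$ define
\[
\gamma(n)=\int\big(I_1(\psi\circ n)-\psi\circ n\big)=Q(n)-\frac1{12},
\qquad\text{where}\quad Q(n)=\frac12\int\big(I_1(n^2)-n^2\big).
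\]
Then $\gamma(n)\geq0$, and $Q$ is a positive definite quadratic form on $N_\bR$.

\begin{lemma}[cf.~\cite{ER94}]\label{lem:lamina}
Any $r$ linearly independent primitive vectors $n_1,\dots,n_r$ with $\gamma(n_i)=0$ form a basis of $N$.
\end{lemma}

\begin{proof}
The function $\psi\circ n_i$ is affine on each simplex of $\cT$. So $n_i$ maps each simplex into an interval $[j,j+1]$ with $j\in\bZ$. Suppose that $x\in X_\bR$ satisfies $n_i(x)\in\bZ$ for all $i$. Then every $n_i$ is constant on the simplex that contains $x$ in its relative interior. That simplex is therefore a vertex, and $x\in X$.
\end{proof}

Let $u$ be polyhedral. Near a relative interior point of a wall $F$, the function $u$ is the sum of an affine function and $\kappa_F\max(n_F-s_F,0)$. Here $n_F\in N$ is primitive, $s_F$ is its value on $F$, and $\kappa_F>0$. Measure area parallel to $F$ so that $X\cap n_F^\perp$ has covolume one, and put
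\[
w_F=\kappa_F\operatorname{area}(F)/[X:Y].
\]

\begin{proposition}\label{prop:walls}
Let $u$ be polyhedral with vertices in $X_d$, and let $F$ run through its walls modulo $Y$. Then $b=\sum_Fw_Fn_F^2$. Moreover, as $k\to\infty$ through the multiples of $d$,
\[
k^2\int(I_ku-u)\longrightarrow\sum_Fw_F\gamma(n_F)=c(b)-\frac1{12}\sum_Fw_F .
\]
\end{proposition}

\begin{proof}
The distributional Hessian of $u$ is the sum, over all walls, of $\kappa_F\,n_F\otimes n_F$ times the area measure of $F$. The Hessian of the periodic function $u-q$ has mean zero. This gives $b=\sum w_Fn_F^2$. It follows that $\sum w_FQ(n_F)=c(b)$, which is the last equality.

For the limit, first consider $f=\max(n-j/k,0)$, with $n$ primitive and $j\in\bZ$. The function $I_kf-f$ is supported within distance $O(1/k)$ of the hyperplane $n=j/k$, and is invariant under $X_k\cap n^\perp$. Give $X$ covolume one. By translation and scaling, the integral of $I_kf-f$ per unit area of the hyperplane is $k^{-2}$ times a constant depending only on $n$. Locally $\psi\circ n$ is an affine function plus one such $f$, with $k=1$, for each nearby integer $j$. So this constant is $\gamma(n)$.

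Now $I_ku-u$ is $O(1/k)$, and it vanishes on the simplices of $\frac1k\cT$ that meet no wall. For any fixed $R$, the simplices within distance $R/k$ of the faces of codimension two contribute $O(k^{-3})$ to its mean value. If $R$ and then $k$ are large, every other simplex meets at most one wall $F$. On such a simplex $u$ is an affine function plus $\kappa_F\max(n_F-s_F,0)$, and $ks_F\in\bZ$. Hence $F$ contributes $w_F\gamma(n_F)k^{-2}+O(k^{-3})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main2}}
Assume \ref{it:mat}, with $b=\sum w_in_i^2$, and put
\[
u=q+\sum w_i\,\beta\circ n_i .
\]
This is an affine function plus $\sum w_i\,\psi\circ n_i$. So it is convex, and its maximal domains of linearity are the chambers of the arrangement of hyperplanes $n_i\in\bZ$. The vertices of these chambers lie in $X$ by unimodularity, and $u=q$ on $X$. Hence $u=I_1q$, and the chambers are the maximal Delaunay cells.

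Every simplex of $\frac1k\cT$ thus lies in a chamber of the finer arrangement $n_i\in\frac1k\bZ$. Therefore $I_ku=u$ for all $k$. By Notation~\ref{not:defect}, the model of index one attached to $u$ in \ref{it:model} has $\Delta_k=0$ for all large $k$. This proves \ref{it:all}, which clearly implies \ref{it:inf}.

Assume \ref{it:inf}, so that some model has $\Delta_k=0$ for infinitely many $k$. By \eqref{eq:defect} this excludes \ref{it:ent}. So \ref{it:poly} holds, and $\int(I_ku-u)=0$ for infinitely many $k$. Proposition~\ref{prop:walls} gives $b=\sum w_Fn_F^2$, with $\gamma(n_F)=0$ for all $F$. By Lemma~\ref{lem:lamina}, $b$ is matroidal. \qed

\subsection{Proof of Theorem~\ref{thm:defect}}
In case \ref{it:ent} we have $k^2\Delta_k\to\infty$. In case \ref{it:poly}, \eqref{eq:defect} and Proposition~\ref{prop:walls} give $\liminf k^2\Delta_k\geq c(b)-p(b)/12$.

Conversely, let $b=\sum w_in_i^2$ with $n_i$ primitive. Maximizing $\sum w_i$ for given vectors $n_i$ is a linear program with rational data, so it suffices to consider rational $w_i$. Then $u=q+\sum w_i\,\beta\circ n_i$ is polyhedral and $\sum_Fw_F=\sum_iw_i$. The model attached to $u$ in \ref{it:model} satisfies $k^2\Delta_k\to c(b)-\frac1{12}\sum w_i$. This proves the formula.

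Finally suppose that $c(b)=p(b)/12$. Then there are expressions $b=\sum w_in_i^2$ for which $\sum w_i\gamma(n_i)$ is arbitrarily small. Since $Q$ is positive definite, only finitely many primitive $n$ have $\gamma(n)=0$, and there is a $\delta>0$ with $\gamma(n)\geq\delta Q(n)$ for all the others. The total contribution of the latter vectors to $b$ therefore tends to zero. So $b$ lies in the closed cone spanned by the finitely many $n^2$ with $\gamma(n)=0$, and it is matroidal by Lemma~\ref{lem:lamina}. \qed

\subsection{Proof of Theorem~\ref{thm:main1}}
Every Euclidean lattice of rank $r\leq3$ has an obtuse superbase \cite{CS92}. This means that in suitable integral coordinates
\[
b(x,x)=\sum_{0\leq i<j\leq r}w_{ij}(x_i-x_j)^2,\qquad x_0=0,\quad w_{ij}\geq0 .
\]
The forms $x_i-x_j$ make up a unimodular system, so $b$ is matroidal. Since $r\leq g$, \ref{it:low} follows from Theorem~\ref{thm:main2}.

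Let $g\geq4$ and $X=D_4\oplus\bZ^{g-4}$, where $D_4\subset\bZ^4$ consists of the vectors with even coordinate sum. Let $b$ be twice the standard inner product. Choose a sublattice $Y\subset X$ whose elementary divisors are the given polarization type. The quotient of the split torus with character lattice $X$ by the periods $t^{b(y,\cdot)}$, $y\in Y$, is an abelian variety over $K$. It has a polarization of that type with monodromy form $b$ \cite{Mum72}, \cite[Ch.~III]{FC90}.

Suppose that $b=\sum w_in_i^2$ is matroidal. As we saw, the maximal Delaunay cells are then the chambers of the arrangement $n_i\in\bZ$. Let $v\in D_4$ be one of the vectors $(\pm1,\pm1,\pm1,\pm1)$ or a permutation of $(\pm2,0,0,0)$. The ball with diameter $[0,v]$ has no point of $X$ in its interior. So $0$ and $v$ lie in a common Delaunay cell, and $|n_i(v)|\leq1$.

The restriction of $n_i$ to $D_4$ lies in the dual lattice $\bZ^4\cup(\bZ+\frac12)^4$. The vectors $v$ of the second kind force it to be $0$ or $(\pm\frac12,\pm\frac12,\pm\frac12,\pm\frac12)$. The vectors of the first kind exclude the latter. Hence every $n_i$ vanishes on $D_4$, which contradicts the positivity of $b$. So $b$ is not matroidal, and \ref{it:high} follows from Theorem~\ref{thm:main2}. \qed

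\begin{remark}
For $D_4$ with the standard inner product the maximal Delaunay cells are regular cross-polytopes of circumradius one, which gives $c(b)=\frac{11}{30}$. Taking traces shows that $p(b)=4$. So the infimum in Theorem~\ref{thm:defect} is $\frac1{30}$ for this form.
\end{remark}

\end{document}
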